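# Type FL does not imply type FH

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a group of type FL and cohomological dimension 3 that is not of type FH₃(R) for any nonzero ring R, although a subgroup of index two is of type FH. Hence, for every n ≥ 3, FPₙ does not imply FHₙ, and FHₙ is not a quasi-isometry invariant. In every dimension n ≥ 4 we also construct a Poincaré duality group that has no free cocompact action on an acyclic complex.

## 1. Introduction

Let $R$ be a ring with $1\ne0$. Following Bestvina and Brady [BB], a group $G$ is of *type* $FH_n(R)$ if there is a free $G$-CW complex with finitely many orbits of cells whose reduced homology over $R$ vanishes in degrees below $n$. It is of *type* $FH(R)$ if the complex can be chosen $R$-acyclic. It is of *type* $FL(R)$ if $R$ has a finite resolution by finitely generated free $RG$-modules. We omit $R$ when $R=\mathbb Z$.

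Taking cellular chains gives $FH(R)\Rightarrow FL(R)$ and $FH_n(R)\Rightarrow FP_n(R)$. This paper is about the converses.

### Previously known results

- $FP_n(R)$ and $FH_n(R)$ agree for $n\le2$. Over $\mathbb Z$, both converses hold for finitely presented groups [Br, VIII.7].
- The infinitely presented groups of type FP constructed in [BB], [L] and [BL] are of type FH. Leary [L, §3] records that no example was known to distinguish FP, FL and FH over $\mathbb Z$, or FL and FH over $\mathbb Q$.
- There is a crystallographic group that is FL but not FH over $\mathbb Q(e^{2\pi i/3})$ [L, §3]. There are also virtually abelian rational Poincaré duality groups that are not $FH(\mathbb Q)$ [F]. These obstructions come from torsion, and the groups are $FH_n(R)$ for all $n$ and $R$.
- For $n\ge3$, whether $FP_n(R)$ implies $FH_n(R)$ is stated as an open problem in [BKV] and [W]. Alonso [A] proved that $FP_n$ is a quasi-isometry invariant. The same question for $FH_n(R)$ is stated as open in [W].
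- The infinitely presented Poincaré duality groups of [D1], [L] and [KLS] act freely and cocompactly on acyclic manifolds. The $PD_4$ group without an aspherical manifold model announced in [O] has a finite classifying space, so it is of type FH.

### New results

**Theorem A.** *There is a group $G$ of type FL and cohomological dimension 3 such that*

1. *$G$ is not of type $FH_3(R)$ for any nonzero ring $R$;*
2. *$G$ has a subgroup of index two that is of type FH.*

**Corollary.** *Let $R\neq0$ and $n\ge3$. Then $FL(R)$ does not imply $FH(R)$, and $FP_n(R)$ does not imply $FH_n(R)$. Neither $FH(R)$ nor $FH_n(R)$ is invariant under quasi-isometry, or even under commensurability of torsion-free groups.*

Both occurrences of 3 in Theorem A are optimal. For the degree, this is because $FP_2=FH_2$. For the dimension, an FL group of dimension at most 2 has a stably free relation module, which becomes free after adding trivial generators. Attaching 2-cells to the Cayley graph along a basis then gives an acyclic complex.

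**Theorem B.** *For every $n\ge4$ there is an $n$-dimensional Poincaré duality group over $\mathbb Z$, of type FL, that is not of type $FH_3(R)$ for any nonzero ring $R$.*

A compact ANR has finite homotopy type [We]. So these groups have no free, proper, cocompact action on an $R$-acyclic manifold or ANR homology manifold. They are necessarily infinitely presented, so Theorem B does not address Wall's question for finitely presented groups.

### Method

Weis [W, §§3, 5, 6] shows that a free resolution of finite type can be handled as a geometric object. Its basis elements behave like cells of bounded diameter, and comparison maps and homotopies move supports a bounded distance. Weis uses this to carry chain complexes across quasi-isometries.

In a similar step, we carry them across *local isomorphisms* $G_i\to G$. A hypothetical acyclic $G$-complex then yields a $G_i$-complex with large $H_1$ and with $H_2=0$. By an argument going back to Stallings [St], the fundamental group of this complex looks free to every nilpotent order. We build $G$ so that a certain commutator relation is nevertheless forced to hold there.

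The constructions use Davis's reflection method [D1, D2], graph-wreath products [KM], and a twisted Bestvina–Brady kernel. As in [BL], we pass through a quotient of a 2-complex group whose associated cover is acyclic.

**Conventions.** We write $[a,b]=aba^{-1}b^{-1}$. Given an epimorphism $\pi_1X\to Q$, we write $X_Q$ for the associated cover. If $n$ lies in the kernel, $[n]\in H_1(X_Q)$ is the class of its based lift, so that $[\gamma n\gamma^{-1}]=\gamma[n]$. Homology is integral unless stated otherwise.

## 2. The obstruction

**Definition 2.1.** A *tower* is a finite connected complex $O$ with epimorphisms $\pi_1O\to G_1\to G_2\to\cdots$ whose covers $O_i=O_{G_i}$ satisfy the following.

- **(T1)** $H_1(O_i)$ is a free $\mathbb ZG_i$-module, and $H_1(O_i)\to H_1(O_{i+1})$ is zero.
- **(T2)** There are 2-cycles $z_1,\dots,z_r$ in $O_1$ whose images form a $\mathbb ZG_i$-basis of $H_2(O_i)$ for every $i$.
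- **(T3)** $H_j(O_i)=0$ for $j\ge3$.

The *limit* of the tower is $G=G_\infty=\varinjlim G_i$.

We have $C_*(O_\infty)=\varinjlim C_*(O_i)$. Hence $H_1(O_\infty)=0$, and (T2) and (T3) also hold for $i=\infty$.

Let $D(i)$ be obtained from $C_*(O_i)$ by adding $r$ free generators in degree 3 with boundaries $z_1,\dots,z_r$. Its homology is $\mathbb Z$ in degree 0, $H_1(O_i)$ in degree 1, and zero otherwise. In particular $D(\infty)$ is a finite free resolution, so **the limit of a tower is of type FL**.

**Definition 2.2.** Let $k$ be a field and $M$ a $kQ$-module. A *Magnus extension* of $Q$ by $M$ is a group $E$ with the following data.

- Normal subgroups $U_1\ge U_2\ge\cdots$ with $E/U_1=Q$, $\bigcap U_m=1$ and $[U_m,U_n]\le U_{m+n}$.
- $E$-equivariant homomorphisms $\ell_m:U_m\to M^{\otimes m}$ with kernel $U_{m+1}$, such that
$$\ell_{m+n}([a,b])=\ell_m(a)\otimes\ell_n(b)-\ell_n(b)\otimes\ell_m(a)\qquad(a\in U_m,\ b\in U_n).\tag{1}$$

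Define words $c_j$ in $2^j$ variables by $c_0(y)=y$ and $c_{j+1}(\mathbf y,\mathbf y')=[c_j(\mathbf y),c_j(\mathbf y')]$.

**Lemma 2.3.** *Let $d=2^j$ and $y_1,\dots,y_d\in U_1$. If the vectors $\ell_1(y_\nu)$ are linearly independent over $k$, then $c_j(y_1,\dots,y_d)\in U_d\setminus U_{d+1}$.*

*Proof.* By (1) and induction, $\ell_d$ of this element is a linear combination of the permutations of $\ell_1(y_1)\otimes\dots\otimes\ell_1(y_d)$. The unpermuted tensor has coefficient 1. ∎

**Proposition 2.4.** *Let $(O,G_i)$ be a tower with limit $G$. Let $X\subset O$ be a connected subcomplex containing the base point, such that $H^2(X;kG_i)=0$ for all fields $k$ and all $i<\infty$. Suppose that $G\times\mathbb Z^l$ is of type $FH_3(R)$ for some $l\ge0$ and some $R\ne0$.*

*Then there are a field $k$, an index $i<\infty$, a Magnus extension $E$ of $G_i$ by $M=H_1(O_i;k)$, and a lift $\psi:\pi_1X\to E$ of $\pi_1X\to G_i$ such that*
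$$\ell_1(\psi(n))=[n]\quad\text{for all }n\in\ker(\pi_1X\to G_i).\tag{2}$$

*Proof.* Put $G_i'=G_i\times\mathbb Z^l$ and $G'=G\times\mathbb Z^l$. Let $\widehat Y$ be a complex showing that $G'$ is $FH_3(R)$.

**Step 1: passing to a field.** If $R\otimes\mathbb Q\ne0$, take $k=\mathbb Q$. Otherwise the additive group of $R$ has finite exponent, so it has a direct summand $\mathbb Z/p^a$, and we take $k=\mathbb F_p$. In both cases the universal coefficient theorem gives $\widetilde H_j(\widehat Y;k)=0$ for $j\le2$.

**Step 2: transporting the comparison maps.** Let $Y=\widehat Y/G'$ and $\Lambda=\pi_1Y$. The group $\Lambda$ is finitely presented and $G_1'$ is finitely generated. So $\Lambda\to G'$ lifts to an epimorphism $\Lambda\to G'_{i_0}$ for some finite $i_0$. For $i_0\le i\le\infty$ put
$$C(i)=C_*(Y_{G_i'};k),\qquad D'(i)=D(i)\otimes C_*(\mathbb R^l;k).$$
These are complexes of finitely generated free $kG_i'$-modules, with compatible bases. Since $H_1(O_i)$ is free abelian, $H_1(D'(i))=H_1(O_i;k)$ and $H_2(D'(i))=0$.

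The augmented complexes $C(\infty)$ and $D'(\infty)$ are exact through degree 2. Hence there are chain maps $f:D'(\infty)\to C(\infty)$ and $g:C(\infty)\to D'(\infty)$ in degrees at most 3, and homotopies $\alpha,\beta$ with
$$1-gf=\partial\alpha+\alpha\partial,\qquad 1-fg=\partial\beta+\beta\partial$$
in degrees at most 2. Choose $f$ to send base vertex to base vertex.

Give $G'_{i_0}$ and its quotients the word metrics coming from one finite generating set. Choose $\rho$ so that every matrix entry of $f,g,\alpha,\beta$, and of the differentials of $C(i_0)$ and $D'(i_0)$, is supported in the ball of radius $\rho$. There are only finitely many words of length at most $4\rho$. So for some finite $i\ge i_0$, the map $G_i'\to G'$ is a bijection between the balls of radius $2\rho$. Fix this $i$.

Lift the entries of $f,g,\alpha,\beta$ to the $\rho$-ball of $G_i'$. The chain map and homotopy identities involve products of at most two entries, so they remain true over $kG_i'$. Thus
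$$f_*:M\xrightarrow{\ \cong\ }H_1(C(i)),\qquad H_2(C(i))=0.$$
Let $K=\ker(\Lambda\to G_i')=\pi_1(Y_{G_i'})$. We identify $H_1(K;k)$ with $M$ using $f_*$. Since $H_2(K;k)$ is a quotient of $H_2(C(i))$, it is zero.

**Step 3: the extension.** Let $I$ be the augmentation ideal of $kK$. Then $\operatorname{Tor}_1^{kK}(k,I)=H_2(K;k)=0$. The module $kK/I^m$ has a finite filtration whose quotients are trivial modules, so $\operatorname{Tor}^{kK}_1(kK/I^m,I)=0$. Therefore multiplication $I^m\otimes_{kK}I\to I^{m+1}$ is an isomorphism. Applying $k\otimes_{kK}-$ and using induction, we find that multiplication induces
$$M^{\otimes m}=(I/I^2)^{\otimes m}\cong I^m/I^{m+1}.$$
This isomorphism is equivariant for conjugation by $\Lambda$.

Let $E_m$ be the group of units of the ring $k\Lambda/I^mk\Lambda$ represented by elements $(1+u)\lambda$ with $u\in I$ and $\lambda\in\Lambda$. Then $E_1=G_i'$. The map $E_{m+1}\to E_m$ is onto, with kernel $1+I^m/I^{m+1}\cong M^{\otimes m}$.

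Let $E$ be the preimage of $G_i$ in $\varprojlim E_m$. Put $U_m=\ker(E\to E_m)$ and $\ell_m(1+u)=u \bmod I^{m+1}$. Expanding a commutator gives (1), so $E$ is a Magnus extension.

**Step 4: lifting to $E_2$.** Put $\overline C=C_1(i)/\partial C_2(i)$, which contains $M$ as the kernel of $\partial$. Let $y$ be the base vertex, and set
$$\mathcal E=\{(c,q)\in\overline C\rtimes G_i' : \partial c=qy-y\}.$$
For a based loop $\lambda$, write $\tilde\lambda$ for the 1-chain of its based lift modulo boundaries, and $\bar\lambda$ for its image in $G'_i$. The formulas
$$(m,\lambda)\mapsto(m+\tilde\lambda,\bar\lambda),\qquad (m,\lambda)\mapsto(1+m)\lambda$$
define epimorphisms from $M\rtimes\Lambda$ to $\mathcal E$ and to $E_2$. Both have kernel $\{(-[n],n):n\in K\}$, so they identify $\mathcal E$ with $E_2$.

Now $\gamma\mapsto(f(\tilde\gamma),\bar\gamma)$ is a homomorphism $\psi_2:\pi_1X\to\mathcal E=E_2$. It lifts $\pi_1X\to G_i$ and satisfies (2).

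**Step 5: lifting further.** The obstruction to lifting $\psi_m:\pi_1X\to E_m$ to $E_{m+1}$ lies in $H^2(\pi_1X;M^{\otimes m})$. This group injects into $H^2(X;M^{\otimes m})$. By (T1), $M$ is a free $kG_i$-module, and hence so is $M^{\otimes m}$. Since $X$ is finite, the hypothesis gives $H^2(X;M^{\otimes m})=0$. We therefore get compatible lifts $\psi_m$ for all $m$, and we take $\psi=\varprojlim\psi_m$. ∎

## 3. Chamber constructions

We say that a complex *is a wedge of* connected subcomplexes $P_a$ if it receives a homotopy equivalence from $\bigvee P_a$ whose restriction to each summand is freely homotopic to the inclusion. In that case its homology in positive degrees is $\bigoplus H_*(P_a)$, and it is aspherical if every $P_a$ is. The property persists when further cells are attached to the individual $P_a$.

Let $L$ be a connected, locally finite, finite-dimensional flag complex. We write $|\sigma|$ for the number of vertices of a simplex $\sigma$.

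For a vertex $v$, let $D_v$ be its closed star in the barycentric subdivision. For a nonempty simplex $\sigma$, the set $D_\sigma=\bigcap_{v\in\sigma}D_v$ is a cone on a subcomplex $\partial D_\sigma\cong\operatorname{Lk}\sigma$. For $x\in L$, the set $\sigma(x)=\{v:x\in D_v\}$ is a nonempty simplex. It equals $\sigma$ exactly on $D_\sigma\setminus\partial D_\sigma$.

Let $\mathcal A$ be either the right-angled Artin group $A_L$ or the right-angled Coxeter group $W_L$. Let $\mathcal A_\sigma$ be the subgroup generated by the vertices of $\sigma$. Let $P\supset L$ be a connected complex, and put $\sigma(x)=\emptyset$ for $x\in P\setminus L$. Davis's basic construction is
$$\mathcal U(\mathcal A,P)=(\mathcal A\times P)/\!\sim,\qquad (a,x)\sim(a',x)\iff a^{-1}a'\in\mathcal A_{\sigma(x)}.$$
Its *chambers* are the copies $aP$ of $P$. The next lemma is a standard argument of Davis.

**Lemma 3.1.** *$\mathcal U(\mathcal A,P)$ is a wedge of its chambers.*

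*Proof.* For $a\ne1$, let $\tau(a)$ be the set of vertices $v$ such that some shortest word for $a$ ends in $v^{\pm1}$. The normal form theorem for graph products [G] gives two facts. First, $\tau(a)$ is a nonempty simplex. Second, $a$ is the unique shortest element of $a\mathcal A_\sigma$ if $\sigma\cap\tau(a)=\emptyset$, and is not a shortest element otherwise.

Let $\mathcal U_n$ be the union of the chambers $aP$ with $a$ of length at most $n$. By these facts, $\mathcal U_n$ is obtained from $\mathcal U_{n-1}$ by attaching, separately for each $a$ of length $n$, a copy of $P$ along $\bigcup_{v\in\tau(a)}D_v$. This union is contractible, because all intersections of its members are cones. So the wedge decomposition of $\mathcal U_{n-1}$ extends to $\mathcal U_n$. Now pass to the union over $n$. ∎

For Artin groups we need a version with a free action. Let $Z$ be a finite connected flag complex with vertex set $\mathcal V$. Let $T^\sigma\subset(S^1)^{\mathcal V}$ be the coordinate subtorus of a simplex $\sigma$. Define
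$$\mathcal T(Z)=\{(x,z)\in Z\times(S^1)^{\mathcal V}:z\in T^{\sigma(x)}\}.$$
This is a finite complex of dimension $\dim Z+1$ that contains $Z=Z\times\{1\}$. It is built by attaching the *blocks* $D_\sigma\times T^\sigma$ along $\partial D_\sigma\times T^\sigma$, for the nonempty simplices $\sigma$ in order of decreasing $|\sigma|$.

**Lemma 3.2.** *Let $\pi_1Z\to Q$ be onto and let $L=Z_Q$. Then $\mathcal T(Z)$ has a connected regular cover $\mathcal T_Q$, natural in $Q$, with deck group $A_L\rtimes Q$, such that:*

1. *The preimage of $Z$ is a disjoint union of copies $aL$ of $L$, for $a\in A_L$, called sheets. The stabiliser of the sheet $1L$ is $Q$.*
2. *$\mathcal T_Q$ is a wedge of its sheets.*
3. *Each $\pi_1T^\sigma$ injects into the deck group.*

*Proof.* The complex $L$ is flag, since it covers a flag complex. Let $S_L=\bigcup_{\sigma\subset L}T^\sigma$ be its Salvetti complex. The group $A_L\rtimes Q$ acts on the universal cover $\widetilde S_L$, with $Q$ fixing the base vertex. It also acts on $L$ through $Q$. Put
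$$\mathcal T_Q=\{(x,y)\in L\times\widetilde S_L: y\text{ lies over }T^{\sigma(x)}\}.$$
The diagonal action is free, with quotient $\mathcal T(Z)$. Statements 1 and 3 are immediate.

The space $\mathcal T_Q$ is built from blocks $D_\sigma\times\mathbb R^{|\sigma|}$, one for each simplex $\sigma$ of $L$ and each coset of $A_\sigma$ in $A_L$. Collapsing the Euclidean factors gives a map to $\mathcal U(A_L,L)$ that carries sheets homeomorphically to chambers. By the gluing lemma, applied in order of decreasing $|\sigma|$, this map is a homotopy equivalence. Lemma 3.1 now gives connectedness and statement 2. ∎

**Lemma 3.3.** *In the setting of Lemma 3.2, suppose that all vertex links of $Z$ are connected and all edge links are nonempty. Then $H^2(\mathcal T(Z);V)=0$ for $V=k[A_L\rtimes Q]$ and every field $k$.*

*Proof.* The module $V$ is free over $k[\pi_1T^\sigma]$, so $H^q(T^\sigma;V)=0$ for $q\neq|\sigma|$. By the Künneth formula,
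$$H^2\big((D_\sigma,\partial D_\sigma)\times T^\sigma;V\big)\cong\widetilde H^{\,1-|\sigma|}(\operatorname{Lk}\sigma;k)\otimes H^{|\sigma|}(T^\sigma;V).$$
The first factor vanishes by hypothesis when $|\sigma|\le2$, and for degree reasons when $|\sigma|\ge3$. Now induct over the blocks. ∎

## 4. An infinite chain of commutators

**Proposition 4.1.** *There are a finite connected 2-complex $B$ and elements $x_i,g_i$ ($i\ge0$) of $\Gamma=\pi_1B$ such that:*

- **(a)** $x_{i-1}=[x_i,g_ix_ig_i^{-1}]$ *for $i\ge1$;*
- **(b)** $B\cup_{x_i}e^2$ *is aspherical for each $i$;*
- **(c)** *some homomorphism from $\Gamma$ to the free group $F(g,t)$ sends $x_i\mapsto1$ and $g_i\mapsto t^igt^{-i}$ for all $i$.*

*Proof.* We first obtain (a)–(c) in an infinite complex and then embed that complex suitably.

Let $J$ be a flag triangulation of the presentation complex of
$$\langle x,g,t\mid t^{-1}xt=[x,gxg^{-1}]\rangle.$$
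Let $\chi:J\to S^1$ induce the exponent sum of $t$, and let $\bar J$ be the corresponding infinite cyclic cover. Put $x_j=t^jxt^{-j}$ and $g_j=t^jgt^{-j}$. Then $\bar J$ is homotopy equivalent to the presentation complex of
$$\langle x_j,g_j\ (j\in\mathbb Z)\mid x_{j-1}=[x_j,g_jx_jg_j^{-1}]\rangle.$$

*The complex $\bar J\cup_{x_i}e^2$ is aspherical.* For $n>i$, let $K_n$ be the subcomplex of this presentation complex given by the generators with $|j|\le n$ and the relators with $-n<j\le n$. It collapses to the rose on $x_n,g_{-n},\dots,g_n$.

In this free group every $x_j$ is nontrivial, by downward induction. Indeed, if $x_j\ne1$ commuted with $g_jx_jg_j^{-1}$, it would commute with $g_j$ and so be a power of $g_j$. That is impossible, because $x_j$ lies in the normal closure of $x_n$.

A nontrivial commutator in a free group is not a proper power [Sch]. A one-relator complex whose relator is nontrivial and not a proper power is aspherical [LS, III.11.1]. So each $K_n\cup_{x_i}e^2$ is aspherical, and hence so is their union.

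*Definition of $B$.* Define $\phi:\mathcal T(J)\to S^1$ by $\phi(p,z)=\chi(p)\prod_v z_v$. Let $\overline{\mathcal T}$ be the associated infinite cyclic cover.

For each nonempty $\sigma$, the map $\phi_*$ sends $\pi_1T^\sigma$ onto $\mathbb Z$. So the preimage of the block of $\sigma$ is a single block
$$(D_\sigma,\partial D_\sigma)\times T^{|\sigma|-1}\times\mathbb R.$$
There are finitely many blocks, and $\dim D_\sigma+|\sigma|-1\le2$. By the gluing lemma and cellular approximation, $\overline{\mathcal T}$ is homotopy equivalent to a finite 2-complex $B$.

The preimage of $J$ in $\overline{\mathcal T}$ is $\bar J$. This gives elements $x_i,g_i\in\Gamma$ satisfying (a). Projecting $\overline{\mathcal T}$ to $J$ and then killing $x$ gives (c).

*Proof of (b).* Apply Lemma 3.2 with $Q=\mathbb Z$ and $L=\bar J$. The map $\chi$ lifts to a real function on $\bar J$, and the product of the coordinates lifts to a real function on $\widetilde S_L$. So $\phi$ lifts to a real function on $\mathcal T_{\mathbb Z}$. It follows that $\overline{\mathcal T}=\mathcal T_{\mathbb Z}/H$, where $H$ is the kernel of a homomorphism $A_L\rtimes\mathbb Z\to\mathbb Z$ that is the identity on the factor $\mathbb Z$.

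Thus $H$ is a complement to the stabiliser of a sheet, and it permutes the sheets simply transitively. The $H$-cover of $\overline{\mathcal T}\cup_{x_i}e^2$ is therefore $\mathcal T_{\mathbb Z}$ with exactly one 2-cell attached to each sheet. It is a wedge of copies of $\bar J\cup_{x_i}e^2$, so it is aspherical. ∎

Put $Q_i=\Gamma/\langle\!\langle x_i\rangle\!\rangle$. By (a) there are epimorphisms $Q_0\to Q_1\to\cdots$. Let $Q_\infty$ be their limit. We use two consequences of the proposition.

**(S1)** For $i<\infty$, we have $H_2(B_{Q_i})=0$, and $H_1(B_{Q_i})$ is the free $\mathbb ZQ_i$-module on $[x_i]$. This holds because, by (b), attaching one free orbit of 2-cells along $x_i$ makes $B_{Q_i}$ contractible. By (a), the map $H_1(B_{Q_i})\to H_1(B_{Q_{i+1}})$ is zero. Hence $B_{Q_\infty}$ is acyclic.

**(S2)** Fix $i\ge1$ and put $d=2^i$. List the products $g_1^{e_1}\cdots g_i^{e_i}$, for $e\in\{0,1\}^i$, in lexicographic order as $q_1,\dots,q_d$. By (c) they are distinct in $Q_i$. By (a),
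$$x_0=c_i(q_1x_iq_1^{-1},\dots,q_dx_iq_d^{-1}).$$
The word $c_{i-1}$ takes the value $x_1$ on the first half of this list and the value $g_1x_1g_1^{-1}$ on the second half.

## 5. Proof of Theorem A

### The group

Put $h=g_0$. By (c), $h$ has infinite order in every $Q_i$, and there is a homomorphism $\varepsilon:Q_\infty\to\mathbb Z/2$ with $\varepsilon(h)=1$.

Wedge a circle $s$ to $B$ and put $s'=s^{-1}x_0$. Form $Z'$ by attaching two 2-cells along
$$[s,hsh^{-1}]\qquad\text{and}\qquad[s',hs'h^{-1}].\tag{3}$$
Extend $\Gamma\to Q_i$ to $\pi_1Z'$ by $s\mapsto1$.

Choose a finite flag 2-complex $Z\simeq Z'$ with connected vertex links and nonempty edge links. For example, triangulate $Z'$, take the mapping cylinder of the inclusion of its 1-skeleton, and give that a flag triangulation (compare [L, §6]). Set
$$L_i=Z_{Q_i},\qquad G_i=A_{L_i}\rtimes Q_i,\qquad X=\mathcal T(Z),\qquad O=X\cup_se^2.$$

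The complex $Z\cup_se^2$ is homotopy equivalent to $B$ with two 2-cells attached, along the trivial loop and along $[x_0,hx_0h^{-1}]$. Both loops lift to null-homologous loops in $B_{Q_i}$. By (S1), the $Q_i$-cover of $Z\cup_se^2$ therefore has $H_1$ free on $[x_i]$. Its $H_2$ is free of rank two, with bases corresponding to the two cells and hence compatible as $i$ varies.

By Lemma 3.2, the homology of $O_i$ in positive degrees is obtained by inducing these modules from $Q_i$ to $G_i$. So $(O,G_i)$ is a tower, and $H_1(O_i)$ is free on $[x_i]$. The limit
$$G=A_{L_\infty}\rtimes Q_\infty$$
has a finite free resolution of length 3. It contains $\mathbb Z^3$, because $Z$ contains a triangle. So $G$ is of type FL and has cohomological dimension 3.

### The group is not of type FH₃(R)

Suppose that it is. By Lemma 3.3, Proposition 2.4 applies and gives $k,i,E,\psi$.

We claim that $\psi(s)=1$. Otherwise $\psi(s)\in U_m\setminus U_{m+1}$ for some $m\ge1$. Put $u=\ell_m(\psi(s))\ne0$. By (1) and the first relation in (3),
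$$u\otimes hu=hu\otimes u.$$
So $hu$ is a nonzero scalar multiple of $u$. But $u$ is a nonzero element of the free $kG_i$-module $M^{\otimes m}$. Its finite support cannot be invariant under $h$, which has infinite order. This proves the claim.

The second relation in (3) gives $\psi(s')=1$ in the same way. Therefore $\psi(x_0)=\psi(ss')=1$.

On the other hand, (2) gives $\ell_1(\psi(q_\nu x_iq_\nu^{-1}))=q_\nu[x_i]$. These vectors are linearly independent, since the $q_\nu$ are distinct in $G_i$. By (S2) and Lemma 2.3, $\psi(x_0)\neq1$. This contradiction proves part 1.

### A subgroup of index two is of type FH

Let $Q^0=\ker\varepsilon$ and $G^0=A_{L_\infty}\rtimes Q^0$. We define a $Q^0$-equivariant map $Z'_{Q_\infty}\to B_{Q_\infty}$.

On $B_{Q_\infty}$, take the identity. The lifts of the base point are indexed by $q\in Q_\infty$. Send the lift of $s$ at $q$ to the constant loop if $\varepsilon(q)=0$, and to the lift of $x_0$ at $q$ if $\varepsilon(q)=1$.

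Then the lift of $s$ at $q$ becomes null-homotopic when $\varepsilon(q)=0$, and the lift of $s'$ at $q$ becomes null-homotopic when $\varepsilon(q)=1$. Since $\varepsilon(qh)\ne\varepsilon(q)$, every lift of a relator in (3) maps to a commutator with one null-homotopic entry. So the map extends equivariantly over the 2-cells.

Composing with a lift of $Z\simeq Z'$ gives a cellular $Q^0$-map $L_\infty\to B_{Q_\infty}$. The group $G^0$ permutes the sheets of $\mathcal T_{Q_\infty}$ transitively, with stabiliser $Q^0$. Attach the mapping cylinder of this map to every sheet, $G^0$-equivariantly.

The result is a free cocompact $G^0$-complex. By Lemma 3.2 it is a wedge of the mapping cylinders, which are acyclic by (S1). So $G^0$ is of type FH. ∎

The Corollary follows. Type FL implies $FL(R)$ and $FP_n(R)$, type FH implies $FH(R)$ and $FH_n(R)$, and $G^0$ is quasi-isometric to $G$.

## 6. Proof of Theorem B

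### A 4-manifold with boundary

Let $\Omega$ be a compact orientable 4-dimensional handlebody with handles of index at most 2 and with $\Omega\simeq B$. Dually, $\Omega$ is built from a collar of $\partial\Omega$ by attaching handles of index at least 2. So $\partial\Omega$ is connected and $\pi_1\partial\Omega\to\Gamma$ is onto.

Embed a once-punctured torus $\Sigma$ in $\partial\Omega$ whose standard generators $a,b$ map to $x_1$ and $g_1x_1g_1^{-1}$. To do this, attach two bands to a disc along suitable disjoint arcs, with half-twists as needed for orientability. The knot $\partial\Sigma$ represents $x_0$. Let $\mu$ be its meridian and $\lambda$ the longitude determined by $\Sigma$. In the fundamental group of the knot exterior, $\lambda=[a,b]$.

Take two copies $\Omega_1,\Omega_2$ of $\Omega$, and the Hopf link in $\partial D^4$. Glue a tubular neighbourhood of $\partial\Sigma_j$ in $\partial\Omega_j$ to a tubular neighbourhood of the $j$th component of the link, matching $\lambda_j$ with the zero framing. This gives a compact orientable 4-manifold
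$$P=\Omega_1\cup D^4\cup\Omega_2\simeq(B\cup_{x_0}e^2)\vee(B\cup_{x_0}e^2).$$

The exterior of the Hopf link is $T^2\times[0,1]$. So $Z=\partial P$ is the union of the two knot exteriors $Z_1,Z_2$ along a torus. With the base point on that torus, we have in $\pi_1Z$
$$\mu_1=\lambda_2^{\pm1},\qquad\mu_2=\lambda_1^{\pm1},\qquad[\lambda_1,\lambda_2]=1.\tag{4}$$

For $i\ge1$ put $\bar Q_i=Q_i*Q_i$. Both $\pi_1P$ and $\pi_1Z$ map onto $\bar Q_i$.

Cap off $\Sigma_j$ with the standard disc in $D^4$ and push the result into the interior of $P$. This gives embedded tori $F_1,F_2$ with trivial normal bundles, meeting transversely in one point. They lift to $P_{\bar Q_i}$.

The cover $P_{\bar Q_i}$ is homotopy equivalent to a tree of copies of $(B\cup_{x_0}e^2)_{Q_i}$ joined at points. So, by (S1), its first homology is the free $\mathbb Z\bar Q_i$-module on the two copies $[x_i^{(1)}],[x_i^{(2)}]$ of $[x_i]$. Its second homology is free on lifts of $F_1$ and $F_2$, since each torus crosses the corresponding 2-cell once. Its higher homology vanishes.

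### The tower

Give $Z$ a flag PL triangulation with vertex set $\mathcal V$, and put $L_i=Z_{\bar Q_i}=\partial P_{\bar Q_i}$. By Davis's reflection construction [D1; D2, Chapter 11],
$$O_i=\mathcal U(W_{L_i},P_{\bar Q_i})$$
is a 4-manifold without boundary. We orient the chamber of $w$ according to the parity of the length of $w$.

The group $W_{L_i}\rtimes\bar Q_i$ acts on $O_i$, with point stabilisers conjugate to the finite groups $W_\sigma$. Map this group to $(\mathbb Z/2)^{\mathcal V}$ by killing $\bar Q_i$ and sending each vertex of $L_i$ to its image in $\mathcal V$. This map is injective on each $W_\sigma$. So its kernel $G_i$ acts freely, and it preserves orientation. Note that $\bar Q_i\le G_i$.

The quotient $O=O_i/G_i$ is a closed 4-manifold, independent of $i$, made of $2^{|\mathcal V|}$ copies of $P$. By Lemma 3.1, the homology of $O_i$ in positive degrees is the direct sum of the homology of its chambers. It follows that $(O,G_i)$ is a tower. For the cycles in (T2), take one lift of each copy of $F_1$ and $F_2$ in $O$.

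Let $G$ be the limit. It is of type FL.

### The limit is a PD₄ group

Poincaré duality gives $H^j(O;\mathbb ZG)\cong H_{4-j}(O_\infty)$. This group is $\mathbb Z$ for $j=4$ and zero for $j\neq2,4$.

Compare $C_*(O_\infty)$ with the resolution $D(\infty)$. We get $H^j(G;\mathbb ZG)\cong H^j(O;\mathbb ZG)$ for $j\ne2,3$, and an exact sequence
$$0\to H^2(G;\mathbb ZG)\to H_2(O_\infty)\to\operatorname{Hom}_{\mathbb ZG}(H_2(O_\infty),\mathbb ZG)\to H^3(G;\mathbb ZG)\to0.$$
The middle map is the adjoint of the equivariant intersection form. The lifted tori form a $\mathbb Z$-basis of $H_2(O_\infty)$. Each has self-intersection zero and meets exactly one other, in one point. So the middle map is an isomorphism.

Thus $H^*(G;\mathbb ZG)$ is $\mathbb Z$, concentrated in degree 4. Since $G$ is of type FL, it is a $PD_4$ group [Br, VIII.10]. Hence $G\times\mathbb Z^{n-4}$ is a $PD_n$ group of type FL.

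### Applying the obstruction

Let $X\subset O$ be the union of the boundaries of the copies of $P$. It is connected and contains $Z$. Let $X_i$ be its preimage in $O_i$. Alexander–Lefschetz duality gives
$$H^2(X;kG_i)=H^2_c(X_i;k)\cong H_2(O_i,O_i\setminus X_i;k).$$
The space $O_i\setminus X_i$ is the disjoint union of the interiors of the chambers. By Lemma 3.1, its inclusion into $O_i$ is an isomorphism on $H_1$ and $H_2$. So $H^2(X;kG_i)=0$.

Suppose that $G\times\mathbb Z^{n-4}$ is $FH_3(R)$. Take $k,i,E,\psi$ from Proposition 2.4, and put $d=2^i$.

For $j=1,2$, let $N_j$ be the kernel of the epimorphism $\pi_1Z_j\to\pi_1\Omega_j=\Gamma$. Choose lifts $y_{j,\nu}\in\pi_1Z_j$ of the elements $q_\nu x_iq_\nu^{-1}$ of (S2), and put
$$w_j=\psi\big(c_i(y_{j,1},\dots,y_{j,d})\big)\in U_d.$$
The $2d$ vectors $\ell_1(\psi(y_{j,\nu}))=q_\nu[x_i^{(j)}]$ are linearly independent. By Lemma 2.3,
$$\ell_{2d}([w_1,w_2])\ne0.\tag{5}$$

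**Claim.** *For $1\le r\le d$ and $j=1,2$, we have $\psi(N_j)\subset U_r$ and $\psi(\lambda_j)\equiv w_j \pmod{U_{r+1}}$.*

*Proof.* For a given $r$, the inclusion implies the congruence. Indeed, by (S2), the elements $a_j$ and $b_j$ agree modulo $N_j$ with the values of $c_{i-1}$ on the two halves of $(y_{j,1},\dots,y_{j,d})$. The subgroup $U_r/U_{r+1}$ is central in $U_1/U_{r+1}$. So changing $a_j$ and $b_j$ by elements of $N_j$ does not change $\psi([a_j,b_j])=\psi(\lambda_j)$ modulo $U_{r+1}$.

We prove the inclusion by induction on $r$. It holds for $r=1$, because $N_j$ maps trivially to $G_i$.

Suppose it holds for some $r<d$ and both $j$. Since $w_j\in U_d\subset U_{r+1}$, the congruence gives $\psi(\lambda_1),\psi(\lambda_2)\in U_{r+1}$. By (4), also $\psi(\mu_1),\psi(\mu_2)\in U_{r+1}$. So the map $\pi_1Z_j\to E/U_{r+1}$ factors through $\pi_1\partial\Omega$.

The image of $N_j$ in $\pi_1\partial\Omega$ is $\pi_1(\partial\widetilde\Omega)$, where $\widetilde\Omega$ is the universal cover. Hence $\ell_r\psi|_{N_j}$ factors through a $\Gamma$-homomorphism
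$$H_1(\partial\widetilde\Omega)\to V,\qquad V=M^{\otimes r}.$$

We show that every such homomorphism is zero. The module $H_1(\partial\widetilde\Omega)$ is a quotient of $H_2(\widetilde\Omega,\partial\widetilde\Omega)$. The pair $(\Omega,\partial\Omega)$ has no handles of index below 2, so
$$\operatorname{Hom}_\Gamma\big(H_2(\widetilde\Omega,\partial\widetilde\Omega),V\big)=H^2(\Omega,\partial\Omega;V)\cong H_2(\Omega;V).$$
Here $\Gamma$ acts on $V$ through the $j$th free factor $Q_i\le\bar Q_i\le G_i$, and $V$ is free over $kQ_i$. So $H_2(\Omega;V)$ is a direct sum of copies of $H_2(B_{Q_i};k)$, which vanishes by (S1).

Therefore $\psi(N_j)\subset U_{r+1}$, which completes the induction. ∎

Taking $r=d$ in the Claim gives $\psi(\lambda_j)\in U_d$ and $\ell_d(\psi(\lambda_j))=\ell_d(w_j)$. By (1) and (5), $\psi([\lambda_1,\lambda_2])\neq1$. This contradicts (4), and Theorem B is proved. ∎

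## References

- [A] J. M. Alonso, *Finiteness conditions on groups and quasi-isometries*, J. Pure Appl. Algebra 95 (1994).
- [BKV] S. Bader, R. Kropholler and V. Vankov, *Subgroups of word hyperbolic groups in dimension 2 over arbitrary rings*, arXiv:2405.19866.
- [BB] M. Bestvina and N. Brady, *Morse theory and finiteness properties of groups*, Invent. Math. 129 (1997).
- [Br] K. S. Brown, *Cohomology of Groups*, Springer, 1982.
- [BL] T. M. Brown and I. J. Leary, *Groups of type FP via graphical small cancellation*, arXiv:2004.04550.
- [D1] M. W. Davis, *The cohomology of a Coxeter group with group ring coefficients*, Duke Math. J. 91 (1998).
- [D2] M. W. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton University Press, 2008.
- [F] J. Fowler, *Finiteness properties for some rational Poincaré duality groups*, arXiv:1204.4667.
- [G] E. R. Green, *Graph products of groups*, PhD thesis, University of Leeds, 1990.
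- [KLS] R. P. Kropholler, I. J. Leary and I. Soroko, *Uncountably many quasi-isometry classes of groups of type FP*, arXiv:1712.05826.
- [KM] P. H. Kropholler and A. Martino, *Graph-wreath products and finiteness conditions*, arXiv:1407.0302.
- [L] I. J. Leary, *Uncountably many groups of type FP*, arXiv:1512.06609.
- [LS] R. C. Lyndon and P. E. Schupp, *Combinatorial Group Theory*, Springer, 1977.
- [O] OpenAI, *A PD4 group without an aspherical manifold model*, preprint, 2026, github.com/openai/math.
- [Sch] M.-P. Schützenberger, *Sur l'équation $a^{2+n}=b^{2+m}c^{2+p}$ dans un groupe libre*, C. R. Acad. Sci. Paris 248 (1959).
- [St] J. Stallings, *Homology and central series of groups*, J. Algebra 2 (1965).
- [W] J. Weis, *Quasi-isometry invariance of discrete higher filling functions*, arXiv:2601.15140.
- [We] J. E. West, *Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk*, Ann. of Math. 106 (1977).
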